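\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,tikz}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{thm*}{Theorem}
\newcommand{\HH}{\mathbb H}
\newcommand{\tA}{\widetilde A}\newcommand{\tB}{\widetilde B}
\newcommand{\tC}{\widetilde C}\newcommand{\tD}{\widetilde D}
\newcommand{\tE}{\widetilde E}\newcommand{\tF}{\widetilde F}
\newcommand{\tG}{\widetilde G}

\title{On the maximal dimension of hyperbolic Coxeter polyhedra\\ with mutually intersecting facets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a finite-volume Coxeter polyhedron in $\HH^n$ whose facets intersect pairwise has dimension $n\le 17$. The bound is attained by Vinberg's polyhedron for the even unimodular lattice of signature $(17,1)$. No assumption is made on the dihedral angles, the combinatorial type or arithmeticity, and the proof does not use a computer. As a consequence, every reflection group of finite covolume in dimension at least $18$ splits as an amalgamated product.
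\end{abstract}

\section*{Introduction}

A \emph{Coxeter polyhedron} in the hyperbolic space $\HH^n$, $n\ge2$, is a convex polyhedron whose dihedral angles have the form $\pi/m$ with $m$ an integer. We always assume that its volume is finite. Examples are known for $n\le19$ and $n=21$; see \cite{All,Bor}. Khovanskii \cite{Kh} and Prokhorov \cite{P0} proved that $n\le995$. Recent preprints of Guo and Zheng \cite{GZ} and of Kolpakov \cite{Ko} lower this bound to $81$ and to $57$.

A Coxeter polyhedron has \emph{mutually intersecting facets} if any two of its facets meet in $\HH^n$, so that no two are parallel or divergent. Equivalently, all exponents in the Coxeter presentation of its reflection group are finite. This class has been studied under additional hypotheses. Felikson and Tumarkin \cite{FT} classified its simple members, which exist only for $n\le9$. Prokhorov \cite{P1} treated the polyhedra with angles $\frac\pi2,\frac\pi3$, for which Nikulin's work on reflective lattices gives $n\le17$. Bredon \cite{Br} studied the polyhedra with angles $\frac\pi2,\frac\pi3,\frac\pi6$, and showed that for $n\ge7$ no member of the class has an angle smaller than $\frac\pi6$.

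To our knowledge, only the general dimension bounds were available for the class as a whole. We determine its maximal dimension.

\begin{thm*}
If a finite-volume Coxeter polyhedron $P\subset\HH^n$ has mutually intersecting facets, then $n\le17$. The bound is attained by the polyhedron $P_{17}$ of Figure~\ref{fig}.
\end{thm*}

\begin{figure}[h]
\centering
\begin{tikzpicture}[scale=0.75,every node/.style={font=\scriptsize}]
\draw (0,0)--(16,0) (2,0)--(2,1) (14,0)--(14,1);
\foreach \p/\i in {0/1,1/3,2/4,3/5,4/6,5/7,6/8,7/0}{
\fill (\p,0) circle (2.5pt) node[below]{$\alpha_{\i}$};
\fill (16-\p,0) circle (2.5pt) node[below]{$\beta_{\i}$};}
\fill (8,0) circle (2.5pt) node[below]{$x$};
\fill (2,1) circle (2.5pt) node[left]{$\alpha_2$};
\fill (14,1) circle (2.5pt) node[right]{$\beta_2$};
\end{tikzpicture}
\caption{Vinberg's polyhedron $P_{17}\subset\HH^{17}$}\label{fig}
\end{figure}

As in \cite{FT,Br}, which build on work of Borcherds and Allcock \cite{All}, we pass to faces that belong to the same class. Subdiagrams of type $G_2$, $F_4$ and $E_8$ always give such faces. The proof has two main new ingredients. First, a distance estimate at a well-chosen ideal vertex shows that these subdiagrams must occur in large dimensions. Second, the face defined by two orthogonal such subdiagrams has at most two ideal vertices. This reduces the problem to explicit configurations in dimensions $19$, $21$ and $25$. They are fragments of diagrams found by Vinberg \cite{V3}, Borcherds \cite{Bor} and Conway \cite{Co}, and we exclude them one at a time. We do not classify the polyhedra of dimension at most $17$.

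Section~\ref{s1} fixes the notation and describes the geometry at an ideal vertex. Section~\ref{s2} concerns faces. The main theorem and a consequence for reflection groups are stated in Section~\ref{s3}, and the proof occupies Section~\ref{s4}.

\section{Hyperbolic Coxeter polyhedra}\label{s1}

\subsection{Diagrams, faces and cusps}

An \emph{MI-diagram of dimension $n$} is the Coxeter diagram $\Sigma$ of a Coxeter polyhedron $P\subset\HH^n$ with mutually intersecting facets. We identify its nodes with the outer normals in $\mathbb R^{n,1}$, scaled to have square $2$. Two distinct nodes have the \emph{weight}
\[
w(e,f)=-\langle e,f\rangle=2\cos(\pi/m_{ef})<2 .
\]
An edge is \emph{simple}, \emph{double} or \emph{triple} if its weight is $1$, $\sqrt2$ or $\sqrt3$. Subdiagrams are always induced. A \emph{neighbour} of a subdiagram $T$ is a node outside $T$ that is joined to $T$. The remaining nodes outside $T$ form $T^\perp$.

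We use the following facts without further mention.

\begin{theorem}[Vinberg \cite{V1,V2}]\label{vin}
\leavevmode
\begin{enumerate}
\item $\Sigma$ is connected and spans $\mathbb R^{n,1}$. No proper subdiagram defines a polyhedron of finite volume in $\HH^n$.
\item Faces of codimension $k$ correspond to spherical subdiagrams with $k$ nodes. Ideal vertices correspond to affine subdiagrams of rank $n-1$, which we call \emph{cusps}. A spherical subdiagram with $n-1$ nodes lies in the diagrams of exactly two ordinary or ideal vertices.
\item If $X$ is a connected affine subdiagram, then $X\cup X^\perp$ is a cusp. A node outside a cusp, called an \emph{outer node}, is joined to each of its components.
\item Conversely, let an acute-angled polyhedron have a finite Coxeter diagram that spans $\mathbb R^{n,1}$ and contains no dotted edge and no Lann\'er subdiagram. If every connected affine subdiagram is a component of an affine subdiagram of rank $n-1$, then the volume is finite.
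\end{enumerate}
\end{theorem}

An MI-diagram contains no $\tA_1$. Hence \emph{every component of a cusp has rank at least $2$}.

\subsection{Marks and levels}

A connected affine subdiagram $X$ determines a lightlike vector $\delta_X=\sum_{e\in X}\mu(e)e$. We normalize its positive coefficients, the \emph{marks}, by $\min\mu(e)=1$. In types $\tA,\tD,\tE$ these are the usual marks \cite{Bou}. In the other types they are as follows.
\begin{itemize}
\item $\tB_r$: the two leaves of the fork have mark $1$, the leaf $b$ at the double edge has mark $\sqrt2$, and the other nodes have mark $2$.
\item $\tC_r$: the nodes $0,1,\dots,r$ have marks $1,\sqrt2,\dots,\sqrt2,1$.
\item $\tF_4$ has marks $1,2,3,2\sqrt2,\sqrt2$, and $\tG_2$ has marks $1,2,\sqrt3$.
\end{itemize}
Except in type $\tC$, any two nodes of mark $1$ are connected by a path of simple edges.

The \emph{level} in $X$ of a neighbour $z$ is
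\[
\ell_X(z)=-\langle z,\delta_X\rangle=\sum_{e\in X}\mu(e)w(z,e)\ge1 .
\]
The vectors $\delta_X$ for the components of a cusp are proportional. So the ratio of the levels of two outer nodes is the same in every component.

\subsection{The link of an ideal vertex}

For $s\in X$, the \emph{cost} $c(z,s)$ is the square of the orthogonal projection of $z$ to the span of $X\setminus s$. It increases with the weights $w(z,e)$, because the inverse Gram matrix of a spherical diagram has non-negative entries. The \emph{spread} of $z$ in $X$ is $\max_s c(z,s)$.

\begin{lemma}\label{spread}
Let $z$ be a neighbour of $X$.
\begin{enumerate}
\item The spread of $z$ is at least the following value, with equality if $z$ has level $1$.
\[
\begin{array}{c|c|c|c|c|c|c}
\tA_r&\tB_r,\tD_r&\tC_r&\tG_2&\tF_4,\tE_8&\tE_6&\tE_7\\\hline
\lfloor (r+1)^2/4\rfloor/(r+1)&\max(1,r/4)&r/2&2/3&1&4/3&3/2
\end{array}
\]
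\item Let $X$ not be of type $\tC$, let $\mu(s)=1$, and let $z$ be joined to a node of mark $>1$. Then $c(z,s)\ge3/2$. Moreover $c(z,s)\ge2$ unless $(X\setminus s)\cup z$ is of type $F_4$.
\item If $X\ne\tC_2$ and $\ell_X(z)>1$, the spread is at least $4/3$. It is at least $3/2$ if, in addition, $X$ has rank at least $3$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a single simple edge, the cost is a diagonal entry of an inverse Gram matrix; see the tables in \cite{Bou}. At a node of mark $1$ one obtains the values in (1). At a node of larger mark, the spread is at least $r/2$ in types $\tB_r,\tC_r,\tD_r$, and the cost in (2) is at least $2$, except for the node $b$ of $\tB_3$, where it is $3/2$. Monotonicity gives (1) and (2). For (3), note also that a multiple edge at least doubles the cost, and that outside type $\tC$ two simple edges to nodes of mark $1$ create a cycle $\tA_p$, which forces a spread of at least $2$.
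\end{proof}

Let $\sigma=X_1\cup\dots\cup X_m$ be a cusp, placed at infinity in the upper half-space. Its facets are vertical and bound a product $\Delta=\Delta_1\times\dots\times\Delta_m$ of Euclidean simplices. An outer node $z$ gives a hemisphere over a ball with centre $o_z\in\Delta$ and radius $\rho_z$. The distance from $o_z$ to the wall $e$ is $\rho_z w(z,e)/2$, so $\rho_z$ is inversely proportional to the level of $z$. The closed balls cover $\Delta$, and for $z\ne z'$,
\begin{equation}\label{dist}
|o_z-o_{z'}|^2=\rho_z^2+\rho_{z'}^2+w(z,z')\rho_z\rho_{z'} .
\end{equation}
This is the geometric form of Prokhorov's formula; see \cite{P1,Br}.

A vertex $v$ of $\Delta$ is given by choosing the opposite wall $s_i\in X_i$ in each factor. It lies in the ball of $z$ exactly when $\sum_i c(z,s_i)\le2$. In that case we say that $z$ \emph{covers} $v$. If the sum is less than $2$, then $z$ and the diagrams $X_i\setminus s_i$ form a spherical diagram. If it equals $2$, the component of $z$ in this diagram is affine.

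\subsection{Arms and tails}

Let $z$ be an outer node of $\sigma$. An \emph{arm} of $z$ is an induced path $z,s,s'$ with $s,s'\in\sigma$ and $w(s,s')=1$. It is called simple or double according to the edge $zs$.

A \emph{tail} of $z$ is a subdiagram $T\subset\sigma$ such that $T\cup z$ is of type $B_p$ ($p\ge2$) or $D_p$ ($p\ge3$), with $z$ at the end opposite to the double edge or the fork. Thus a node joined to $z$ by a double edge is a tail. So is a pair of orthogonal nodes joined to $z$ by simple edges. Two orthogonal tails form with $z$ a diagram of type $\tB$, $\tC$ or $\tD$.

\begin{lemma}\label{tail}
Let $X=\tC_r$ be a component of $\sigma$. Assume that $X\cup z$ contains no triple edge and no $\tA_p$. Then $X$ contains a tail of $z$. If $r\ge3$, it contains a tail in which only one node is joined to $z$.
\end{lemma}

\begin{proof}
We may assume that all edges from $z$ to $X$ are simple. A double edge of $X$ with exactly one end joined to $z$ is a tail, so assume there is none. If $r=2$, then $z$ is joined to all of $X$, and $\{0,2\}$ is a tail. If $r\ge3$, then $z$ is joined to exactly one of the nodes $1,\dots,r-1$, since two would give an $\tA_p$. Some double edge is not joined to $z$, and the path from that node through this edge is a tail.
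\end{proof}

\section{Faces of polyhedra with mutually intersecting facets}\label{s2}

\subsection{The simple case}

A Coxeter polyhedron is simple exactly when all its cusps are connected.

\begin{theorem}[Felikson, Tumarkin \cite{FT}]\label{ft}
Let $P\subset\HH^n$ have mutually intersecting facets. If $P$ is compact, then $n\le4$. If $P$ is simple and non-compact, then it is a simplex, with $n\le9$, or one particular polyhedron $P_0\subset\HH^4$.
\end{theorem}

The diagram of $P_0$ has more than one cusp, as it contains both $\tA_3$ and $\tC_3$. Every simplex diagram of dimension $7$, $8$ or $9$ consists of an affine diagram and a node attached to it by a simple edge; see \cite{JKRT}.

\subsection{Saturated subdiagrams}

A connected spherical subdiagram is \emph{saturated} if it lies in no larger one. Subdiagrams of type $G_2$ (a triple edge), $F_4$ and $E_8$ are always saturated. We call them \emph{terminal}.

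\begin{lemma}\label{face}
Let $M\subset\Sigma$ be saturated, with $|M|\le n-2$. Then $M^\perp$ is an MI-diagram of dimension $n-|M|$, and it has a cusp if this dimension is at least $5$. For each cusp $\sigma$ of $M^\perp$, there is a unique node $y_\sigma$ such that $M\cup y_\sigma$ and $\sigma$ together form a cusp of $\Sigma$. Every node that extends $M$ to an affine diagram arises in this way.
\end{lemma}

\begin{proof}
The facets of the face defined by $M$ come from the nodes $e$ with $M\cup e$ spherical. These are the nodes of $M^\perp$, so the angles are unchanged. Theorem~\ref{ft} gives the cusp. The cusp of $\Sigma$ containing $\sigma$ also contains $M$, and its components outside $\sigma$ have total rank $|M|$. Hence there is just one such component, consisting of $M$ and one more node. The last assertion follows from Theorem~\ref{vin}(3).
\end{proof}

The next argument is the one used in \cite{Br} for $m_{ef}\ge7$.

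\begin{corollary}\label{weights}
If $n\ge9$, every edge of $\Sigma$ is simple, double or triple.
\end{corollary}

\begin{proof}
Any other edge lies in a saturated subdiagram with at most $4$ nodes. By Lemma~\ref{face} it lies in an affine diagram, which is impossible.
\end{proof}

\emph{From now on, all edges of the diagrams considered are simple, double or triple.}

Let $M$ be saturated of type $G_2,F_4,E_6,E_7$ or $E_8$. Then $y_\sigma$ has mark $1$ and is attached to $M$ by one simple edge. Put $\delta^\sigma=\delta_{M\cup y_\sigma}$. For an outer node $x\in M^\perp$ of $\sigma$, put
\begin{equation}\label{k}
k_\sigma(x)=-\langle x,\delta^\sigma\rangle=w(x,y_\sigma)\in\{1,\sqrt2,\sqrt3\}.
\end{equation}
Call an MI-diagram \emph{balanced} if the levels of any two neighbours of a connected affine subdiagram have ratio $k/k'$ with $k,k'\in\{1,\sqrt2,\sqrt3\}$. By \eqref{k}, \emph{the diagram $M^\perp$ is balanced}.

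Let $\sigma'\ne\sigma$ be another cusp of $M^\perp$. Since $\delta^{\sigma'}-y_{\sigma'}$ lies in the span of $M$,
\begin{equation}\label{h}
h(\sigma,\sigma'):=-\langle\delta^\sigma,\delta^{\sigma'}\rangle=\mu+w(y_\sigma,y_{\sigma'}),
\end{equation}
where $\mu$ is the mark in $M\cup y_\sigma$ of the node of $M$ joined to $y_{\sigma'}$. We have $\mu=2$, unless $y_\sigma$ and $y_{\sigma'}$ are attached to different ends of $F_4$ or $G_2$. In that case we call them \emph{opposite}, and $\mu=\sqrt2$ or $\sqrt3$, respectively.

\section{The dimension bound}\label{s3}

\begin{theorem}\label{main}
Every MI-diagram has dimension at most $17$.
\end{theorem}

The diagram in Figure~\ref{fig} has exactly two cusps, $\tE_8\cup\tE_8$ and $\tD_{16}$. It defines a polyhedron of finite volume in $\HH^{17}$ \cite{V1}, so the bound is sharp.

\begin{corollary}
For $n\ge18$, every discrete reflection group of finite covolume in $\HH^n$ is a non-trivial amalgamated product. The largest dimension in which such a group can have Serre's property FA is $17$.
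\end{corollary}

\begin{proof}
Let $S$ be the set of Coxeter generators. By Theorem~\ref{main}, some product $st$ with $s,t\in S$ has infinite order. The group is then the amalgam of $\langle S\setminus s\rangle$ and $\langle S\setminus t\rangle$ over $\langle S\setminus\{s,t\}\rangle$. For $P_{17}$ all these products have finite order, which implies property FA \cite[I.6.5]{Se}.
\end{proof}

\section{Proof of the main theorem}\label{s4}

Section~\ref{s41} describes the face defined by two orthogonal terminal subdiagrams. Sections~\ref{s42} and~\ref{s43} produce terminal subdiagrams. These results are combined in Section~\ref{s44}.

\subsection{Two orthogonal terminal subdiagrams}\label{s41}

Let $M_1,M_2$ be orthogonal terminal subdiagrams of an MI-diagram $\Sigma$. Assume that $Q=(M_1\cup M_2)^\perp$ has dimension at least $2$. A cusp $\sigma$ of $Q$ extends to a cusp $(M_1\cup y_1)\cup(M_2\cup y_2)\cup\sigma$ of $\Sigma$. We put $\delta_i=\delta_{M_i\cup y_i}$, and use primes for a second cusp.

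\begin{lemma}\label{two}
\leavevmode
\begin{enumerate}
\item If $M_1$ and $M_2$ are both of type $E_8$, then $Q$ has a cusp.
\item $Q$ has at most two cusps. If it has two, then neither $M_i$ is of type $E_8$, the diagram $\Sigma$ is not balanced, and each node of $M_2$ is joined to exactly two nodes of $M_1^\perp$.
\item If $Q$ has exactly one cusp then, after possibly exchanging the indices, $y_2$ is the only neighbour of $M_2$ in $M_1^\perp$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By connectedness, $M_1$ has a neighbour $z_1\in M_2^\perp$ and $M_2$ has a neighbour $z_2\in M_1^\perp$. If $Q$ has no cusp, then $M_i\cup z_i$ is not $\tE_8$, so the projection of $z_i$ to the span of $M_i$ has square at least $4$. Its projection $q_i$ to the span of $Q$ therefore has square at most $-2$. The reverse Cauchy--Schwarz inequality gives $w(z_1,z_2)=|\langle q_1,q_2\rangle|\ge2$, a contradiction.

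We prove (2) and (3) together. Let $\sigma\ne\sigma'$ be cusps of $Q$, and put $h_i=-\langle\delta_i,\delta_i'\rangle$. We have $\langle y_1,y_2'\rangle=\langle\delta_1,\delta_2'\rangle$ and $\langle y_2,y_1'\rangle=\langle\delta_2,\delta_1'\rangle$. Writing $\delta_2=\tau\delta_1$ and $\delta_2'=\tau'\delta_1'$, we obtain
\[
w(y_1,y_2')=\tau'h_1,\qquad w(y_2,y_1')=\tau h_1,\qquad w(y_1,y_2')\,w(y_2,y_1')=h_1h_2 .
\]
So $h_1h_2\in\{1,\sqrt2,\sqrt3,2,\sqrt6,3\}$. By \eqref{h}, each $h_i$ is $\sqrt2$, $\sqrt3$, $2$ or at least $1+\sqrt2$. This forces $h_i\in\{\sqrt2,\sqrt3\}$, so $y_i$ and $y_i'$ are opposite. Hence $M_i\ne E_8$, and there is no third cusp. Also, the two weights above equal $h_1,h_2$ in some order, so $\tau=1$ or $\tau'=1$.

To see that $\Sigma$ is not balanced, take $x\in Q\setminus\sigma$. It is joined to $y_1$ and $y_2$. Suppose that one of the two edges, say $y_1y_2'$, is triple. With the node of $M_1$ joined to $y_1$, it forms a $\tG_2$. In this diagram a node of $M_2$ has level $\sqrt3$, while $x$ has level $2$, $2\sqrt2$ or more than $3$. If both edges are double, then both $M_i$ are of type $F_4$. The two nodes of $M_1$ nearest to $y_1$, the nodes $y_1,y_2'$, and the node of $M_2$ joined to $y_2'$ form an $\tF_4$. In it the third node of $M_1$ has level $\sqrt2$, while $x$ has level at least $3$. Neither situation occurs in a balanced diagram.

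Finally, consider a cusp with $\tau\le1$. With one cusp this holds for a suitable numbering of the $M_i$. With two cusps there is one with $\tau=1$. Let $z\ne y_2$ be a neighbour of $M_2$ in $M_1^\perp$. Its level in $M_2\cup y_2$ is $\tau w(z,y_1)\le\sqrt3$. So its only edge to $M_2$ is a simple edge to the node of mark $\sqrt2$ in $\tF_4$ or of mark $\sqrt3$ in $\tG_2$. Then $M_2\cup z$ is affine, and $z$ is the node $y_2'$ of a second cusp. This proves the remaining assertions.
\end{proof}

\begin{lemma}\label{one}
Assume that $Q$ has exactly one cusp $\sigma$, and that $\dim Q\ge8$ if some $M_i$ is of type $G_2$. Then $\sigma$ is connected, $Q=\sigma\cup x$ for a single node $x$, and $x$ has spread at most $1$. If $\dim Q\ge6$, then $\sigma=\tE_8$ and $x$ has level $1$.
\end{lemma}

\begin{proof}
If $\sigma$ is connected, then $Q$ is a simplex diagram by Theorem~\ref{ft}, so $\sigma$ has a single outer node in $Q$.

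Number the $M_i$ as in Lemma~\ref{two}(3), and work in $M_1^\perp=M_2\cup y_2\cup Q$. Let $g\in M_2$ be the node whose removal from $M_2\cup y_2$ leaves $D_8$, $B_4$ or $A_2$. Put $\kappa=2/3$ if $M_2=G_2$ and $\kappa=1$ otherwise. Fixing the vertex $g$ in the factor of $M_2\cup y_2$ gives a face $\Delta'$ of the link, isometric to the link of $\sigma$. Choose units in which the ball of $x\in Q\setminus\sigma$ has $\rho_x^2=2/k_x^2$, where $k_x=w(x,y_2)$. Its section by the plane of $\Delta'$ has squared radius $\rho_x^2-\kappa$, and these sections cover $\Delta'$.

We claim that the sections have disjoint interiors. For $\kappa=1$ this follows from \eqref{dist}, since $\rho_x^2-1\le\rho_x^2/2$. For $\kappa=2/3$, the squared radius is $2\rho_x^2/3$ if $k_x=1$ and at most $\rho_x^2/3$ otherwise. By \eqref{dist}, the sections of $x\ne x'$ can overlap only if $k_x=k_{x'}=1$ and $w(x,x')=0$. Suppose this happens. Then $\sigma$ is disconnected.

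Let $z$ cover a vertex of $\Delta'$ given by nodes of mark $1$ in $\sigma$. Its cost in $\sigma$ is at most $4/3$. As $Q$ has only one cusp, $z$ lies in no affine subdiagram of $Q$. In particular it has no triple edge in $Q$, by Lemma~\ref{face}, and some component $X$ of $\sigma$ contains no tail of $z$. So the edges from $z$ to $X$ are simple, and $X$ is not of type $\tC$ by Lemma~\ref{tail}. These edges end at nodes of mark $1$ by Lemma~\ref{spread}(2), and two of them would give an $\tA_p$. Hence $z$ has level $1$ in $X$. As $k_x=k_{x'}\le k_z$, so do $x$ and $x'$. Thus $x,y_2,x'$ and a path in $X$ form a cycle $Z$ of type $\tA$. The node $g$ is isolated in $Z^\perp$, contrary to Theorem~\ref{vin}(3). This proves the claim.

A convex body of dimension at least $2$ remains connected when finitely many points are removed. So a single section covers $\Delta'$. The spreads of the corresponding node $x$ in the components of $\sigma$ then have sum at most $2-\kappa$. By Lemma~\ref{spread}, a sum at most $1$ forces $\sigma$ to be connected, and forces $\sigma=\tE_8$ and level $1$ if the rank is at least $5$. A sum at most $4/3$ forces the same conclusion if the rank is at least $7$.
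\end{proof}

\subsection{Existence of a subdiagram $E_8$}\label{s42}

\begin{prop}\label{e8}
Let $M\subset\Sigma$ be saturated of type $G_2,F_4,E_6,E_7$ or $E_8$, and let $Q=M^\perp$. Assume that $Q$ contains no $G_2$ or $F_4$, and that no node $y_\sigma$ lies in a subdiagram $G_2$ or $F_4$ of $\Sigma$. Assume also that $M$ is of type $E$ or that $Q$ has exactly two cusps.
\begin{enumerate}
\item If $Q$ has a disconnected cusp, then it has a disconnected cusp $\sigma$ with an outer node $x$ such that $k_\sigma(x)=1$.
\item If $\dim Q\ge10$, then $Q$ contains $E_8$.
\end{enumerate}
\end{prop}

\begin{proof}
We work in $Q$. By the hypothesis on $y_\sigma$, every outer node $x$ of a cusp $\sigma$ satisfies
\begin{equation}\label{alt}
k_\sigma(x)=1\text{ and $x$ has no double arm,\quad or\quad}k_\sigma(x)=\sqrt2\text{ and $x$ has no simple edge to }\sigma .
\end{equation}
Let $X'\subset\sigma\cup x$ be a connected affine subdiagram through $x$, with marks $\mu$ and cusp $\sigma'$. Write $\delta_{X'}=t\delta^{\sigma'}$. Taking the product with $\delta^\sigma$ gives $t\,h(\sigma,\sigma')=\mu(x)k_\sigma(x)$. A neighbour $e$ of $X'$ has level $t\,k_{\sigma'}(e)$, and by \eqref{alt} each of its edges to $X'$ has weight at least $k_{\sigma'}(e)$. Therefore
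\begin{equation}\label{key}
\sum_{f\in X',\ w(e,f)>0}\mu(f)\ \le\ \frac{\mu(x)\,k_\sigma(x)}{h(\sigma,\sigma')} .
\end{equation}
By \eqref{h} we have $h\ge\sqrt2$, and $h\ge2$ if $M$ is of type $E$.

\smallskip\noindent\emph{Step 1. Let $\sigma$ be disconnected and $k_\sigma(x)=\sqrt2$. Then $x$ is joined to exactly two nodes of $\sigma$, and all edges of $\sigma$ are simple.}

Take $s_1,s_2$ joined to $x$ in different components. Then $X'=\{s_1,x,s_2\}$ is a $\tC_2$. If $M$ is of type $E$, then \eqref{key} shows that $x$ is joined to no other node, and that $x$ has mark $>1$ in every affine subdiagram of $\sigma\cup x$ through it. If $Q$ has two cusps, then $X'$ is the only connected affine subdiagram through $x$. A third node of $\sigma$ joined to $x$ would give another $\tC_2$, so there is none. In either case $\sigma$ has no double edge, since a path from $x$ to the nearest one would be a $\tC_p$ with $x$ as an end.

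In particular, $X'$ has a neighbour attached by a simple edge. The cusp of $X'$ is disconnected, so (1) follows from \eqref{alt}.

\smallskip
Now let $\dim Q\ge10$. By Theorem~\ref{ft} and (1), we can fix a disconnected cusp $\sigma$ and a node $x$ with $k_\sigma(x)=1$. For every $z$ with $k_\sigma(z)=1$, inequality \eqref{key} gives:
\begin{equation}\label{all}
\text{a connected affine subdiagram of $\sigma\cup z$ through $z$ contains all nodes joined to $z$.}
\end{equation}
In particular, for a component $X$ of $\sigma$, no affine subdiagram of $X\cup z$ passes through $z$.

\smallskip\noindent\emph{Step 2. The node $x$ has level $1$ in every component $X$ not of type $\tC$.}

Let $z$ cover a vertex for which the chosen node $s\in X$ has mark $1$. It suffices to show that $\ell_X(z)=k_\sigma(z)$. If $k_\sigma(z)=\sqrt2$, then $z$ has a single edge to $X$, which is double. It ends at a node of mark $1$, since otherwise the cost would be at least $3$. If $k_\sigma(z)=1$, then $(X\setminus s)\cup z$ is spherical. So $z$ is joined to at most one node of $X\setminus s$, and this node has mark $1$ by Lemma~\ref{spread}(2). A double edge would now give a double arm, and two simple edges would give an $\tA_p$. Hence $\ell_X(z)=1$.

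\smallskip\noindent\emph{Step 3. No component $X$ is of type $\tC_r$ with $r\ge3$.}

Otherwise every outer node $z$ has $k_\sigma(z)=1$, by Step 1. It has at least two edges to $X$. Indeed, a single double edge gives a $\tC_p$ in $X\cup z$, a single simple edge to an interior node gives a $\tB_p$, and a single simple edge to an end gives an $F_4$. By Lemma~\ref{tail} and \eqref{all}, $\sigma\setminus X$ contains no tail of $x$. Any two components together contain a tail. So does any component of rank at least $3$, by Step 2 and Lemma~\ref{tail}. Hence $\sigma\setminus X$ has rank $2$, and $r\ge7$.

Let $z$ cover a vertex for which the chosen node of $X$ is $3$. Then $(X\setminus3)\cup z$ is spherical and contains no $F_4$. So $z$ is joined to the node $3$, by a simple edge to one of $2,4$, and to no other node of $X$. This gives an $\tA_2$ or a double arm, a contradiction.

\smallskip\noindent\emph{Step 4. Conclusion.}

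Every component other than $\tA_2$ contains a tail of $x$, and so does every union of two components. Since $\sigma$ has rank at least $9$, it follows from \eqref{all} that $\sigma$ has two components, or three components of which two are $\tA_2$. The largest component $X$ has rank at least $5$, and $x$ has level $1$ in it.

If $X$ has rank at least $7$, then $X\cup x$ contains $E_8$. If there are three components, there is an $E_8$ with branch node $x$ and long leg in $X$. In the remaining case, the other component has rank at least $3$. It contains a path of three nodes with simple edges that starts at the node joined to $x$. There is then an $E_8$ whose long leg runs through $x$ into this path. Its branch node is the node joined to $x$ if $X$ is of type $\tA$, and the branch node of $X$ nearest to $x$ otherwise.
\end{proof}

\begin{corollary}\label{e6}
An MI-diagram of dimension at least $14$ without terminal subdiagrams contains no $E_6$.
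\end{corollary}

\begin{proof}
Otherwise let $M$ be a subdiagram $E_7$ if there is one, and $E_6$ if not. It is saturated, and Proposition~\ref{e8} applies. If $k_\sigma(x)=1$, then $M\cup y_\sigma\cup x$ contains $E_{|M|+1}$. So always $k_\sigma(x)=\sqrt2$, and all cusps of $M^\perp$ are connected. By Theorem~\ref{ft}, $M^\perp$ is a simplex diagram of dimension $7$, $8$ or $9$. One of its cusps has an outer node attached by a simple edge, contrary to \eqref{alt}.
\end{proof}

\subsection{Diagrams without terminal subdiagrams}\label{s43}

\begin{prop}\label{classical}
An MI-diagram $\Sigma$ without terminal subdiagrams has dimension at most $17$. If it is balanced, it has dimension at most $13$.
\end{prop}

Assume the contrary, and put $r=\dim\Sigma-1\ge13$. By Corollary~\ref{e6}, all connected spherical or affine subdiagrams are of type $A,B,C$ or $D$. Fix a cusp $\sigma=X_1\cup\dots\cup X_m$ \emph{with the least possible number of components}, and let $r_i$ be the rank of $X_i$. We shall find two balls whose centres are too far apart for \eqref{dist}.

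\subsubsection{Thin components and corners}

The absence of $F_4$ and $E_6$ gives two rules for an outer node $z$.
\begin{enumerate}
\item[(R1)] If $z$ has a double arm in one component, it has no simple edge to another.
\item[(R2)] If $z$ has simple arms in two components, it has no simple edge to a third.
\end{enumerate}
Put $\lambda_i(z)=\ell_{X_i}(z)^2/2$ in type $\tC$, and $\lambda_i(z)=\ell_{X_i}(z)^2/4$ otherwise. Call $X_i$ \emph{thin} for $z$ if $\lambda_i(z)<1$, and \emph{thick} otherwise. As there is no $F_4$ or $E_6$, the node $z$ has a single edge to a thin component, ending at a node of mark $1$, and one of the following holds.
\begin{itemize}
\item The edge is simple, and $X_i$ is one of $\tA_2,\tA_3,\tA_4,\tB_3,\tB_4,\tC_2,\tD_4$.
\item The edge is double, it starts a double arm, and $\lambda_i(z)=1/2$.
\end{itemize}
The ratios of the $\lambda_i(z)$ do not depend on $z$. Fix an index $j$ for which $\lambda_j$ is least.

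A \emph{corner} is a vertex $v=(s_i)$ of $\Delta$ such that each $R_i=X_i\setminus s_i$ is connected, and $s_i\ne b$ if $X_i$ is $\tB_3$ or $\tB_4$. The diagram $\bigcup R_i$ defines an edge of $P$. If its second endpoint is an ordinary vertex, let $z_v$ be the additional node there. If it is ideal, each component of its cusp contains some $R_i$, by a count of ranks. By minimality of $m$, these components are of the form $R_i\cup z_i$. We then put $z_v=z_j$.

We say that $z_v$ \emph{enters} $X_i$ if it is joined to $R_i$. The cost $c_i=c(z_v,s_i)$ then falls under one of the following cases.
\begin{itemize}
\item $c_i<1$: the type is $\tA$, and $z_v$ has a simple edge to an end of $R_i$. This gives a simple arm.
\item $c_i=1$: the diagram $R_i$ is a tail of $z_v$, attached by a simple edge.
\item $1<c_i<2$: the type is $\tA$. Either $z_v$ has a double edge to an end of $R_i$, or $r_i\ge4$ and $z_v$ has a simple edge to the second node of $R_i$.
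\item $c_i=2$: this occurs only for $i=j$.
\end{itemize}
The node $z_v$ enters at most two components. If it enters two, the costs are $<1$ and $\le1$. Put $d_i=0,1,2$ according as $c_i=0$, $0<c_i\le1$ or $c_i>1$. Then $\sum d_i\le2$.

A single edge to a node of mark $1$ gives level at most $\sqrt2$. Hence:
\begin{enumerate}
\item[(R3)] The node $z_v$ enters every thick component of type $\tA$, $\tD$, $\tB_3$ or $\tB_4$.
\end{enumerate}
We say that $z_v$ is attached to a component of type $\tA$ \emph{by a pair} if it is joined exactly to $s_i$ and to one end of $R_i$, with equal weights. By (R1), this holds whenever the component is thick, $c_i<1$, and $z_v$ has a simple edge to another component.

\subsubsection{Two distant balls}

Among the nodes $z_v$, let $x=z_v$ have the largest ball, and choose units with $\rho_x^2=2$. From now on, the words thin and thick and the numbers $\lambda_i$ refer to $x$.

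Let $t_i=s_i$ if $X_i$ is thick, and let $t_i$ be the node joined to $x$ if $X_i$ is thin. Define a corner $v'=(s_i')$ as follows.
\begin{itemize}
\item In type $\tA$, take a shortest arc containing $t_i$ and all nodes joined to $x$. Let $s_i'$ be a node farthest from this arc.
\item In $\tB_3,\tB_4,\tD_4$, let $s_i'$ be a node of mark $1$ other than $t_i$.
\item In all other cases, let $s_i'$ be a leaf at the end opposite to $t_i$.
\end{itemize}
Put $x'=z_{v'}$, with costs $c_i'$ and numbers $d_i'$. A component that is thick for $x$ is thick for $x'$. Write
\[
D=|o_x-o_{x'}|^2=\sum D_i
\]
according to the factors of $\Delta$. The lower bounds below show in particular that $x'\ne x$. Put $w=w(x,x')\le\sqrt2$. By \eqref{dist},
\begin{equation}\label{seven}
D\le4+2\sqrt2<7 .
\end{equation}
The smallest possible levels are $1,\sqrt2,2$. So if there is a thin component, one of the following holds:
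\begin{equation}\label{split}
\rho_{x'}=\rho_x\ \text{ and }\ D=4+2w,\qquad\text{or}\qquad\rho_{x'}^2\le1\ \text{ and }\ D\le3+\sqrt2\,w\le5 .
\end{equation}

\begin{lemma}\label{est}
\leavevmode
\begin{enumerate}
\item If $X_i$ is thick and is not $\tB_4$ or $\tD_4$, then $D_i\ge r_i-d_i-2d_i'$.
\item If $x$ and $x'$ are both attached to $X_i$ by pairs, then $D_i\ge r_i-2$.
\item If $X_i$ is thin, then $D_i\ge\lambda_i(r_i-4)$. Moreover, $D_i\ge\lambda_i(r_i-2)$ if $c_i'<1$, and $D_i\ge\lambda_ir_i$ if $c_i'=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $a=\sqrt{\lambda_i}$. In a thin component, read $d_i$ as $0$ below. In $\Delta_i$, the centre of a ball is a convex combination of the vertices opposite to the nodes joined to it.

In types $\tB,\tC,\tD$, the vertices of $\Delta_i$ along the diagram have the form $(a,\dots,a,0,\dots,0)$. A fork at the left end gives the vertices $0$ and $(2a,0,\dots,0)$, and a fork at the right end gives $(a,\dots,a,\pm a)$. Suppose that $X_i$ is not $\tC_2,\tB_3,\tB_4$ or $\tD_4$. By the classification of spherical and affine diagrams, the centre of $x$ differs from the vertex $t_i$ only in the $d_i$ coordinates nearest to that end. The same holds for $x'$, $s_i'$ and $d_i'$ at the other end. Hence $D_i\ge a^2(r_i-d_i-d_i')$.

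For the four excluded diagrams, the vertices $t_i$ and $s_i'$ have squared distance at least $a^2r_i$, which gives (3). For $\tB_3$, statement (1) is trivial by (R3). For $\tC_2$, the only remaining case of (1) is $d_i=1$, $d_i'=0$. As the component is thick, $x$ is then joined to $X_i\setminus s_i'$, and $D_i=c(x,s_i')\ge1$.

In type $\tA$, use one coordinate for each edge of the cycle, modulo a common shift. The wall of a node is given by the difference of the two adjacent coordinates. The node $t_i$ and the nodes joined to $x$ lie in an arc with at most $d_i$ edges, and similarly for $x'$. The only exception is cost $1$ in $\tA_3$, where the assertions are trivial. Each of the two gaps between these arcs has at least $(r_i-d_i-2d_i')/2$ edges. The vector $o_x-o_{x'}$ is constant on each gap, and the two constants differ by the level $2a$. Two coordinates, one from each gap, contribute at least $2a^2$ to its square. Hence $D_i\ge a^2(r_i-d_i-2d_i')$.

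For (2), we may assume $r_i\ge3$. The gaps have $r_i-1$ edges in total, and their lengths differ by some $\varepsilon\le2$. The coordinates are $a$ and $-a$ on the gaps and $0$ on the other two edges. So $D_i=a^2\bigl(r_i-1-\varepsilon^2/(r_i+1)\bigr)\ge r_i-2$.
\end{proof}

\subsubsection{Proof of Proposition~\ref{classical}}

\noindent\textbf{Case 1: all components are thick.}
If none is $\tB_4$ or $\tD_4$, Lemma~\ref{est}(1) gives $D\ge r-6$. Otherwise, $x$ and $x'$ both have cost at least $1$ in such a component, by (R3). If neither enters another component, then $D\ge r-4$. If one does, that component is of type $\tA$. Then both enter it and are attached by pairs, so $D\ge r-4-2$. In all cases $D\ge7$, contrary to \eqref{seven}.

\medskip\noindent\textbf{Case 2: $x$ has a simple edge to a thin component.}
By (R1), $x$ has no double arm, so it has level $1$ in every thin component. Since $X_j$ is thin, $x$ has cost less than $2$ in every thick component. A cost in $(1,2)$ there would give a double arm, or an $E_6$ using a node of a thin component. So $c_i\le1$ in thick components. By (R2), at most one of them has $0<c_i<1$.

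Call a component \emph{full} if it is thick with $c_i=1$, or thin and different from $\tA_2$ and $\tA_4$. A full component contains a tail of $x$ with $r_i$ nodes. We establish four properties.

\smallskip
(a) \emph{At most one component is full.} Otherwise take two, say $X_1$ and $X_2$, including the thick one of cost $1$ if it exists. Their tails form with $x$ an affine diagram $X'$ of rank $r_1+r_2$. For $i\ge3$, the diagram $X_i\cap X'^\perp$ contains a connected spherical diagram with $r_i$ nodes, except for at most one index, where we get $r_i-1$ nodes. The components of $X'^\perp$ that contain none of these $m-2$ diagrams have total rank at most $1$, so there are none. Thus the cusp of $X'$ has fewer than $m$ components, a contradiction.

(b) \emph{If $\tA_4$ is thin, then $x$ has no simple edge to another component.} Such an edge would give an $E_6$.

(c) \emph{The node $x$ enters at most one thick component.} If it entered two, one would be full and the other would contain a simple arm. By (a), a thin component would be of type $\tA$ and contain a second simple arm. This contradicts (R2).

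(d) \emph{If there are several thin components, then there are exactly two, one is $\tA_2$, and $x$ enters no thick component.} By (a) and (b), all but at most one are $\tA_2$. By (R2) there are only two. Entering a thick component would violate (a) or (R2).

\smallskip
Let $q$ be the total rank of the thick components. If $\rho_{x'}=\rho_x$, then $x'$ has the same levels as $x$, and all the above applies to $x'$ at $v'$. By \eqref{seven} and \eqref{split}, it suffices to show that $D\ge7$ when the radii are equal and that $D>5$ when they are not.

\emph{Two thin components.} Here $q\ge7$, and no thick component is of a type listed in (R3). If $x'$ enters no thick component, as is the case for equal radii, then $D\ge7$. Otherwise it enters just one, with cost $1$, and the thick components contribute at least $5$. One of the thin components is then not entered by $x'$, so $D>5$ by Lemma~\ref{est}(3).

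\emph{One thin component, of rank $2$.} Here $q\ge11$. If some thick component is $\tB_4$ or $\tD_4$, then by (c) and (R3) none is of type $\tA$. So neither $x$ nor $x'$ enters another thick component, and $D\ge q-4\ge7$. Otherwise Lemma~\ref{est}(1) gives $D\ge q-3$ for equal radii and $D\ge q-5\ge6$ in general.

\emph{One thin component, of rank $3$ or $4$.} Here $q\ge9$. By (a) and (b), $x$ can enter a thick component only with cost less than $1$, and is then attached by a pair. For equal radii the same holds for $x'$, so $D\ge q-2\ge7$ by (R3) and Lemma~\ref{est}.

Suppose the radii differ. If $x'$ enters the thin component, then $D\ge q-3\ge6$. If not, it has a single edge to that component, which is double and starts an arm. By (R1) all its edges to $\sigma$ are double. So $x'$ can enter a thick component only in type $\tA$, and is then attached by a pair. Again $D\ge q-2$.

\medskip\noindent\textbf{Case 3: there are thin components, and all edges from $x$ to them are double.}
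By (R1), all edges from $x$ to $\sigma$ are double. If $x$ enters a thick component, the type is $\tA$ and $x$ is attached by a pair of double edges. Then $x'$ has level at least $2\sqrt2$ there, so it is attached in the same way. Lemma~\ref{est} now gives, for every $i$,
\begin{equation}\label{half}
D_i\ge\tfrac{r_i}2-2,\qquad D_i\ge\tfrac{r_i}2-1\ \text{ if }c_i'<1,\qquad D_i\ge\tfrac{r_i}2\ \text{ if }c_i'=0 .
\end{equation}

\emph{Equal radii.} All edges from $x'$ to $\sigma$ are double too, so $x'$ enters at most one component. Hence $D\ge r/2-2>4$. In each factor, both centres are vertices or midpoints of edges, and $\lambda_i\in\{\frac12,1,2\}$. So $D$ is rational, and \eqref{split} gives $w=1$.

If $x$ and $x'$ were joined to different nodes of a thin component, then $x'$ and a double arm of $x$ would form an $F_4$. So $D_i=0$ for every thin component, and $x'$ enters each of them. By \eqref{half}, there is only one, and its rank is at most $4$. Neither node enters a thick component, so $D\ge9$, contrary to \eqref{seven}.

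\emph{Different radii.} By \eqref{half}, $D\ge r/2-3$. For $r\ge17$ this contradicts \eqref{split}. So $\Sigma$ is balanced, and $D>3$ gives $w>0$.

The node $x$ has mark $\sqrt2$ in an affine subdiagram of $\sigma\cup x$ that has a neighbour of level $1$. For $m\ge2$, take the $\tC_2$ formed by $x$ and two nodes joined to it in different components, one of them thin. For $m=1$, take the $\tB_3$ or $\tB_4$ ending at $x$. A further double edge at $x$ would give a neighbour of level at least $2$, which is impossible in a balanced diagram. Hence $m\le2$, the node $x$ has one edge to each component, and $w=1$. Thus $D\le3+\sqrt2$.

Some component $X_i$ has rank at least $7$. If it is thick, then $d_i=0$ and $d_i'\le1$, so $D\ge5$, a contradiction. If it is thin, then $x'$ is joined only to nodes of $X_i$ within two edges of $s_i'$. So $x'$ and a double arm of $x$ in $X_i$ form an $F_4$. This contradiction proves Proposition~\ref{classical}.\qed

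\subsection{Proof of Theorem~\ref{main}}\label{s44}

Let $\Sigma$ be an MI-diagram of dimension $n\ge18$. Corollary~\ref{weights} applies to it.

\begin{lemma}\label{find}
If $M\subset\Sigma$ is of type $G_2$ or $F_4$, then $M^\perp$ contains $E_8$. If there is no such $M$, then $\Sigma$ contains two orthogonal subdiagrams $E_8$.
\end{lemma}

\begin{proof}
The second assertion follows from Propositions~\ref{classical} and~\ref{e8}(2).

For the first, suppose that $R=M^\perp$ contains no $E_8$. It is balanced and has dimension at least $14$. By Proposition~\ref{classical}, it contains a subdiagram $N$ of type $G_2$ or $F_4$. For every such $N$, the diagram $Q=R\cap N^\perp$ has dimension at least $10$. By Lemmas~\ref{face}, \ref{two} and~\ref{one}, $Q$ has exactly two cusps, and each node of $N$ is joined to exactly two nodes of $R$.

Fix $N$. Suppose that $Q$ contains a subdiagram $N'$ of type $G_2$ or $F_4$. Then $Q\cap N'^\perp$ has dimension at least $6$, and at least $8$ if $N$ or $N'$ is $G_2$. Since $R$ is balanced, Lemma~\ref{two}, applied in $R$, shows that this diagram has exactly one cusp. By Lemma~\ref{one} it contains $E_8$, a contradiction. So $Q$ has no terminal subdiagram.

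Each cusp $\sigma$ of $Q$ has at least two outer nodes in $Q$. Indeed, a single one would cover all vertices, so its spreads would have sum at most $2$. But $\sigma$ has rank at least $9$. By Lemma~\ref{spread}, the sum is at least $\frac32+\frac23$ if there is a component $\tE_7$, at least $\frac43+1$ if there is a component $\tE_6$, and at least $\frac94$ otherwise.

Hence the node $y_\sigma$ extending $N$ is joined to at least three nodes of $R$. It therefore lies in no $G_2$ or $F_4$ of $R$. Proposition~\ref{e8}(2), applied to $N\subset R$, gives an $E_8$ in $Q$, a contradiction.
\end{proof}

\begin{lemma}\label{shape}
$\Sigma$ has a cusp $\tE_8\cup\tE_8\cup Y$ with an outer node $x$ of level $1$ in all three components. If $M\subset\Sigma$ is of type $G_2$ or $F_4$, we can take for $Y$ an affine extension of $M$, and $M^\perp$ is the diagram of $P_{17}$. If there is no such $M$, we can take $Y=\tA_2$ or $Y=\tE_8$.
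\end{lemma}

\begin{proof}
Given $M$, take $E\subset M^\perp$ of type $E_8$. By Lemmas~\ref{two} and~\ref{one}, $(M\cup E)^\perp$ consists of an $\tE_8$ and a node $x$ of level $1$. Let $E'$ be the $E_8$ in this $\tE_8$. We obtain a cusp of $\Sigma$ whose components extend $M,E,E'$, and $x$ is orthogonal to $M,E,E'$. The same lemmas, applied to the pairs $(M,E')$ and $(E,E')$, show that $x$ has spread at most $1$ in the other two components. By Lemma~\ref{spread}(3) it has level $1$ there. So $M^\perp$ has dimension $17$ and contains the diagram of $P_{17}$. Equality follows from Theorem~\ref{vin}(1).

If there is no such $M$, take orthogonal subdiagrams $E,E'$ of type $E_8$. By Lemmas~\ref{two} and~\ref{one}, $(E\cup E')^\perp=Y\cup x$, where $Y$ is a connected cusp and $x$ has spread at most $1$. So $Y$ is one of $\tA_2,\tA_3,\tB_3,\tB_4,\tC_2,\tD_4,\tE_8$, and $x$ has level $1$ unless $Y=\tC_2$. For $\tC_2$, the edges from $x$ are simple and $x$ is not joined to both ends of a double edge. As $\Sigma$ has no $G_2$ or $F_4$, the edges from $x$ to the two components $\tE_8$ are simple as well.

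Suppose that $Y\ne\tA_2,\tE_8$. Then all nodes of $Y$ but one form a tail of $x$. Together with $x$ and the tail $D_8$ in the component containing $E'$, they form an affine diagram. In it, the omitted node of $Y$ has level at least $2$, and the omitted node of $E'$ has level $1$. This is impossible, since $E^\perp$ is balanced.
\end{proof}

Thus $n\in\{19,21,25\}$. Name the nodes of the first two components as in Figure~\ref{fig}, and let $y\in Y$ be the node joined to $x$.

Removing $\alpha_1$ and $\beta_1$ from Figure~\ref{fig} leaves a $\tD_{16}$. By a count of ranks, the rest of its cusp is $(Y\setminus y)\cup z$ for one new node $z$. The nodes $\alpha_1,\beta_1$ have level $1$ in $\tD_{16}$, so they are joined to $z$ with the same weight $k$. Then $z$ has level $2k$ in the first two components, and hence in $Y$. This level also equals $\mu+w(z,y)$, where $\mu=2$ for $Y=\tA_2$ and $\mu$ is as in \eqref{h} otherwise. The solutions of $\mu+w(z,y)=2k$ are
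\[
\mu=2,\ k=1,\ w(z,y)=0\qquad\text{and}\qquad\mu=k=w(z,y)\in\{\sqrt2,\sqrt3\}.
\]

This computation applies to every $M$ of type $G_2$ or $F_4$. Since $M^\perp$ has just two cusps, $y$ and $z$ are the only nodes extending $M$ to an affine diagram. So two opposite extending nodes are always joined.

This excludes the second solution. Let $f\in Y\setminus y$ be the node joined to $z$. For $k=\sqrt3$, the diagram $\{z,\alpha_1\}$ is a $G_2$ with opposite extending nodes $f$ and $\alpha_3$. For $k=\sqrt2$, the diagram $\{f,z,\alpha_1,\alpha_3\}$ is an $F_4$, with opposite extending nodes $\alpha_4$ and the node of $Y$ next to $f$. In neither case are they joined.

Hence $z$ has simple edges to $\alpha_1$, to $\beta_1$ and to the nodes of $Y$ next to $y$. It has no other edge to the cusp or to $x$.

\subsubsection{The case $n=19$}

The node $z$ and the horizontal path in Figure~\ref{fig} form an $\tA_{17}$. The rest of its cusp has rank $1$, which is impossible.

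\subsubsection{The case $n=21$}

Here $Y=\tF_4$, with nodes $f_0=y,f_1,\dots,f_4$, and $z$ is joined to $f_1$. The nodes $\beta_i$ ($i\ne1$), $x$ and $f_0,\dots,f_3$ form a $\tB_{12}$. The rest of its cusp is an $\tE_8$, consisting of $\alpha_1,\dots,\alpha_8$ and a new node $u$ joined to $\alpha_8$. We compare levels in these two components.
\[
\begin{array}{c|ccc}
&\beta_1&\alpha_0&z\\\hline
\tB_{12}&1&2&2\\
\tE_8&w(u,\beta_1)&2+w(u,\alpha_0)&2+w(u,z)
\end{array}
\]
The rows are proportional, so $w(u,\beta_1)=1$ and $w(u,\alpha_0)=w(u,z)=0$. Exchanging $\alpha$ and $\beta$ gives a node $u'$ joined to $\beta_8$ and $\alpha_1$. Its levels in the two components above are $2$ and $2+w(u,u')$, so $w(u,u')=0$.

The nodes $u,\alpha_8,\alpha_0,x,f_0,f_1,z,\beta_1$ form a cycle $Z=\tA_7$, in which $\alpha_1$, $\alpha_7$ and $\beta_3$ have level $1$. The diagram $Z^\perp$ has rank $13$ and contains the mutually orthogonal diagrams
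\[
D_5=\{\alpha_2,\dots,\alpha_6\},\qquad A_7=\{\beta_2,\beta_4,\beta_5,\dots,\beta_8,u'\},\qquad A_1=\{f_3\}.
\]
They have $13$ nodes in total, so each component of $Z^\perp$ has exactly one further node. Let $W$ be the component of $f_3$, and let $g$ be its further node. Since $W\ne\tA_1$, the list of affine diagrams leaves two possibilities.
\begin{itemize}
\item $W=\tB_6$ consists of $D_5$, $f_3$ and $g$. The levels of $\alpha_1$ and $\alpha_7$ are $1+2w(g,\alpha_1)$ and $2+2w(g,\alpha_7)$.
\item $W=\tE_8$ consists of $A_7$, $f_3$ and $g$. The marks of $(u',\beta_4)$ are $(1,6)$ or $(3,2)$. The levels of $\alpha_1$ and $\beta_3$ are $\mu(u')+4w(g,\alpha_1)$ and $\mu(\beta_4)+4w(g,\beta_3)$.
\end{itemize}
In each case the two levels must be equal. This is impossible, because a rational difference of two weights is an integer.

\subsubsection{The case $n=25$}

Here the cusp $\sigma$ has three components $\tE_8$, which share one vector $\delta$, and $\Sigma$ contains no $G_2$ or $F_4$. The nodes of $\sigma\cup x$ span the even unimodular lattice $\Lambda=\mathrm{II}_{25,1}$. Let $S=\Sigma\cap\Lambda$. All edges of $S$ are simple, so $S$ has no Lann\'er subdiagram.

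We claim that $X^\perp\subset S$ for every connected affine $X\subset S$. Suppose that $a\in X^\perp\setminus S$. Since $\Lambda$ is unimodular, $a=a_0+\sqrt2\,a_1$ with $a_0,a_1\in\Lambda$ and $a_1\ne0$. Both vectors are orthogonal to the lightlike vector $\delta_X\in\Lambda$, so their squares are even and non-negative. From $\langle a_0,a_0\rangle+2\langle a_1,a_1\rangle=2$ we see that $a_0$ has square $2$ and that $a_1$ is a multiple of $\delta_X$. Thus a node $e\in S$ has a double edge to $a$ exactly when it is a neighbour of $X$. It has a simple edge to $a$ exactly when $\langle a_0,e\rangle\ne0$.

Since $\sigma\subset S$, the diagram $X$ is not a component of $\sigma$, so $\langle\delta_X,\delta\rangle\ne0$. Hence the first component of $\sigma$ contains a neighbour $s$ of $X$, joined to some $s'\in X$. The vector $a_0$ has non-positive products with the nodes of $\sigma$ and is not a multiple of $\delta$. So $\langle a_0,\delta\rangle<0$, and the second component of $\sigma$ contains a node $t$ with a simple edge to $a$. This node lies in $X^\perp$. Then $t,a,s,s'$ form an $F_4$, a contradiction. This proves the claim.

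By Theorem~\ref{vin}(4), $S$ defines a polyhedron of finite volume. So the reflection subgroup of $\mathrm O(\mathrm{II}_{25,1})$ has finite index. By Conway's theorem \cite{Co}, this index is infinite. This contradiction completes the proof of Theorem~\ref{main}.\qed

\end{document}
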